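\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mF}{\mathbb{F}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Coind}{\mathrm{Coind}}
\newcommand{\lk}{\mathrm{lk}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{ddef}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{ex}[subsubsection]{Example}
\renewcommand{\thepart}{\Roman{part}}

\title[Group ring cohomology]{Group ring cohomology of hyperbolic groups and a question of Serre}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cohomology with group ring coefficients, ends of groups, hyperbolic groups, right-angled Coxeter groups, Frobenius extensions}
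\subjclass[2020]{20J06; 20F67; 20F55}

\begin{document}

\begin{abstract}
Serre asked whether, for a finitely presented group $G$ and a field $\mF$, every $G$-invariant subspace of $H^n(G,\mF G)$ has dimension $0$, $1$ or $\infty$. We show that the answer is negative over every field and in every degree $n\ge 3$, even for torsion-free hyperbolic groups.

In degree three we prove a realisation theorem. Every action of a finitely generated group on a finitely generated abelian group, or on a finite dimensional space over a prime field, occurs as the third cohomology of a hyperbolic group with coefficients in its group ring.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is concerned with the following {\bf question} of Serre, recorded by Farrell \cite{Farrell1} in 1974: ``If $G$ is a finitely presented group and $\mF$ a field, does every $G$-invariant subspace of $H^n(G,\mF G)$ have dimension $0$, $1$ or $\infty$?'' We follow the formulation in the introduction of \cite{Margolis}. A positive answer would extend to all degrees the theorem of Freudenthal and Hopf that a finitely generated group has $0$, $1$, $2$ or infinitely many ends.

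The known results are positive. Farrell studied the case $n=2$ in \cite{Farrell1} and, under finiteness assumptions, the lowest degree in which $H^\ast(G,\mF G)$ is non-zero in \cite{Farrell2}. Margolis \cite[Theorem~A]{Margolis} proved for all countable groups that the cohomology in this lowest degree has dimension $1$ or $\infty$. He also proved that, if it has countable dimension and a non-zero finite dimensional invariant subspace, then it is one dimensional. The general question is described there as wide open.

We answer it in the negative. Our main results are as follows.
\begin{enumerate}[(A)]
\item Let $R$ be $\mZ$ or a prime field, $Q$ a finitely generated group and $A\neq0$ an $RQ$-module which is finitely generated over $R$. There are a torsion-free hyperbolic group $G$ and an epimorphism $G\to Q$ such that $H^3(G,RG)\cong A$ as $RG$-modules (Theorem~\ref{ThmA}).
\item For every $n\ge3$ and every finitely generated abelian group $A$, there is a torsion-free hyperbolic group $G$ with $H^n(G,\mZ G)\cong A$ and $H^n(G,\mF G)\cong A\otimes\mF$ for all fields $\mF$ (Theorem~\ref{ThmB}).
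\end{enumerate}
The bound $n\ge3$ is optimal. Moreover, the theorem of Margolis already fails one degree above the lowest non-vanishing one, see Corollary~\ref{CorSerre}.

In Part~I we compute the cohomology of certain groups built from right-angled Coxeter groups. The closest earlier work is Davis's formula \cite{Davis1} for $H^\ast(W,\mZ W)$, with $W$ a finitely generated Coxeter group, and its equivariant refinement in \cite{DDJO}. When the nerve of $W$ is a connected closed surface, the top cohomology is $\mZ$ or $\mZ/2$, see also \cite{BM}. Our observation is that {\em several} surfaces can be placed on {\em one} vertex set. In Section~\ref{SecExt} we give a presentation of the third cohomology of a semidirect product $W\rtimes Q$, using the Frobenius property of group algebras of finite groups. This yields an explicit counterexample on $61$ generators, Example~\ref{Ex61}.

In Part~II we construct the nerves needed for (A) and (B). In Section~\ref{SecSat} we realise an arbitrary module by identifying distant vertices of a $2$-complex, and in Section~\ref{Sec3} we deduce (A). In Section~\ref{SecHigh} we obtain (B) by showing that Osajda's construction \cite{Osajda} of hyperbolic Coxeter groups of large dimension preserves the relevant property of the nerve.

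\part{Cohomology of reflection groups}

\section{Preliminaries}

Throughout, $R$ is $\mZ$ or a prime field and $\mF$ is an arbitrary field.

\subsection{Frobenius extensions of group rings}

\subsubsection{} The group $H^n(G,RG)$ is a right $RG$-module. We regard it as a left module via $g\mapsto g^{-1}$. If $H<G$ has finite index, then $RG$ is a Frobenius extension of $RH$, so $\Ind^G_H\cong\Coind^G_H$. We need two standard consequences, see \cite[Chapters~III and~VIII]{Brown}.

\begin{lemma}\label{LemFrob}
Let $H$ be a subgroup of $G$.
\begin{enumerate}[(i)]
\item If $H$ has finite index, then $H^n(H,RH)\cong H^n(G,RG)$ as $RH$-modules.
\item If $H$ is finite and $M=\Ind_H^GR_\chi$ for a character $\chi:H\to\{\pm1\}$, then $\Ext^q_{RG}(M,RG)=0$ for $q>0$. Furthermore, $\Hom_{RG}(M,RG)$ is the module of linear forms on $M$ which vanish on all but finitely many of the summands $gR_\chi$.
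\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is Shapiro's lemma for $RG\cong\Coind^G_HRH$. In part (ii), the $RH$-module $RG$ is induced, hence coinduced, from an $R$-module $N$. So $\Ext^q_{RG}(M,RG)\cong\Ext^q_R(R,N)$. The description of $\Hom_{RG}(M,RG)$ is obtained by taking the coefficient of $1\in G$.
\end{proof}

\subsubsection{}\label{UCT} A torsion-free hyperbolic group $G$ has a finite classifying space. By the universal coefficient theorem, $H^{n+1}(G,\mZ G)=0$ then implies $H^n(G,\mF G)\cong H^n(G,\mZ G)\otimes\mF$.

\subsection{Flag complexes}

\subsubsection{} Let $L$ be a simplicial complex with vertex set $S$. We write $L[U]$ for the full subcomplex on $U\subseteq S$. We call $L$ {\bf flag} if every finite non-empty set of pairwise adjacent vertices is a simplex. An {\bf empty square} is a cycle of length four without a diagonal. A flag complex without empty squares is {\bf $5$-large}.

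\subsubsection{}\label{Covers} Both properties pass to covering spaces. Indeed, cliques and $4$-cycles in a covering map injectively to the base, and the simplices which fill them there can be lifted.

\subsubsection{}\label{Dran} The {\bf special subdivision} of a simplicial $2$-complex is defined as follows. Each edge $ab$ receives a midpoint $m_{ab}$. Each triangle $abc$ receives three interior vertices $a',b',c'$, and is cut into ten triangles: $a'b'c'$, three of the form $m_{ab}a'b'$ and six of the form $am_{ab}a'$. By \cite{Dranishnikov}, the special subdivision of any simplicial $2$-complex is $5$-large.

\subsection{Right-angled Coxeter groups} Let $L$ be a finite dimensional flag complex, with possibly infinite vertex set $S$. We refer to \cite{Davis2} for the following facts, and to \cite{Chepoi} for median graphs.

\subsubsection{} The group $W=W_L$ is generated by $S$, with relations $s^2=1$ for $s\in S$ and $st=ts$ for adjacent $s,t$. The sign character $\varepsilon$ sends each $s\in S$ to $-1$. The subgroup $W_U$ generated by $U\subseteq S$ is $W_{L[U]}$.

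The {\bf Davis complex} $\Sigma$ is the cube complex with vertex set $W$ and with a cube of dimension $|T|$ for each coset $wW_T$, where $T$ is empty or a simplex of $L$. It is CAT(0), and in particular contractible. Its $1$-skeleton $\Sigma^1$ is the Cayley graph of $W$. This graph is median: any three vertices have a unique median, which lies on a geodesic between any two of them.

\subsubsection{}\label{Walls} Each wall (hyperplane) of $\Sigma$ divides $W$ into two half-spaces. The edges through a wall all carry the same {\bf label} in $S$. A geodesic from $u$ to $v$ passes once through each wall separating $u$ from $v$, and through no other. So the labels of these walls are the letters of a reduced word for $u^{-1}v$.

Two walls {\bf cross} if all four intersections of their half-spaces are non-empty, or equivalently if they are the two walls of some square. Walls which cross have distinct, adjacent labels.

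\subsubsection{} For $w\in W$, let $S(w)$ be the set of $s\in S$ for which $ws$ is shorter than $w$. It is empty only for $w=1$. If $S$ is finite, the main result of \cite{Davis1} is an isomorphism of abelian groups
\begin{equation}\label{EqDavis}
H^i(W,\mZ W)\;\cong\;\bigoplus_{w\in W}\widetilde H^{i-1}\bigl(L[S\setminus S(w)];\mZ\bigr).
\end{equation}
We will need this only in Section~\ref{SecHigh}.

\section{Extended Coxeter groups}\label{SecExt}

In this section, $Q$ is a free group of finite rank, possibly trivial.

\subsection{Definitions}

\begin{ddef}
A {\bf $Q$-nerve} is a simplicial complex $L$, not necessarily connected, with a free simplicial action of $Q$ such that $Q\backslash L$ is a finite flag simplicial complex of dimension two.
\end{ddef}

A $Q$-nerve is locally finite, and it is flag by \ref{Covers}. Its compactly supported cohomology $H^2_c(L;R)$ is an $RQ$-module. It is spanned over $R$ by the classes $[T]$ of the cochains $T^\ast$ dual to the oriented triangles $T$.

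\begin{ddef}
A $Q$-nerve $L$ is {\bf saturated} over $R$ if, for every vertex $s$, the classes of the triangles which contain $s$ span $H^2_c(L;R)$ over $R$.
\end{ddef}

\subsubsection{}\label{DefG} For a $Q$-nerve $L$ we set $\widehat G=W_L\rtimes Q$. Such semidirect products appear in Davis's reflection group trick \cite[Chapter~11]{Davis2}. The group $\widehat G$ is finitely generated and acts on $\Sigma$ with finitely many orbits of cubes. The stabiliser of the vertex $1$ is $Q$. Since $Q$ acts freely, the stabiliser of the cube $W_T$, for a simplex $T$, is the finite group $W_T$.

Let $G$ be the kernel of the homomorphism $\widehat G\to(\mZ/2)^{Q\backslash S}$ which is trivial on $Q$ and sends each $s\in S$ to the basis element given by its orbit. It has finite index in $\widehat G$ and contains $Q$. In particular, it surjects onto $Q$.

\begin{lemma}\label{LemTF}
The group $G$ is torsion-free, of cohomological dimension at most three.
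\end{lemma}
\begin{proof}
The vertices of a simplex $T$ lie in distinct $Q$-orbits, so the normal subgroup $G$ meets each conjugate of $W_T$ trivially. Thus $G$ acts on the contractible $3$-complex $\Sigma$ with free groups as vertex stabilisers and with trivial stabilisers for all other cubes. The equivariant cohomology spectral sequence bounds the cohomological dimension by three, and this excludes torsion.
\end{proof}

\subsection{The third cohomology}

\begin{prop}\label{PropH3}
Let $L$ be a $Q$-nerve and set $A=H^2_c(L;R)$.
\begin{enumerate}[(i)]
\item The module $H^3(\widehat G,R\widehat G)$ is the quotient of $RW\otimes_RA$ by the span of the elements
$$w(1+s)\otimes[T],\qquad\mbox{for $w\in W$, $T$ an oriented triangle and $s\in T$.}$$
Here $W$ acts on the first factor and $Q$ acts diagonally.
\item If $L$ is saturated over $R$, then $H^3(\widehat G,R\widehat G)\cong A$, with $W$ acting by $\varepsilon$. Consequently $H^3(G,RG)\cong A$, with $G$ acting through $G\to Q$.
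\end{enumerate}
\end{prop}
\begin{proof}
Let $C_\bullet$ be the cellular chain complex of $\Sigma$ over $R$. It is a resolution of $R$, so we have a spectral sequence
$$E_1^{pq}=\Ext^q_{R\widehat G}(C_p,R\widehat G)\;\Rightarrow\;H^{p+q}(\widehat G,R\widehat G).$$
As $Q$ is free, $E_1^{0q}=H^q(Q,R\widehat G)$ vanishes for $q\ge2$. For $p\ge1$, the module $C_p$ is a finite direct sum of modules induced from characters of finite subgroups. By Lemma~\ref{LemFrob}(ii), we then have $E_1^{pq}=0$ for $q>0$, while $E_1^{p0}$ is the module $C^p_c$ of finitely supported $p$-cochains on $\Sigma$. Hence
$$H^3(\widehat G,R\widehat G)\;\cong\;\mathrm{coker}\,(\delta:C^2_c\to C^3_c).$$

For an oriented simplex $T=(s_1,\dots,s_p)$, we orient the cube $W_T$ by the edges from $1$ to $s_1,\dots,s_p$, and write $\langle T\rangle$ for the dual cochain. Each $s\in T$ reverses this orientation. Therefore $w\otimes T^\ast\mapsto w\langle T\rangle$ identifies $C_c^3$ with the quotient of $RW\otimes_RC^2_c(L;R)$ by the elements $w(1+s)\otimes T^\ast$ with $s\in T$.

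The $3$-cubes which contain the square $W_{\{s,t\}}$ are the $W_{\{u,s,t\}}$, for the triangles $\{u,s,t\}$ of $L$. So
$$\delta\bigl(w\langle s,t\rangle\bigr)\;=\;-\sum_uw\langle u,s,t\rangle .$$
Since $\sum_u(u,s,t)^\ast$ is the simplicial coboundary of $(s,t)^\ast$, passing to the cokernel of $\delta$ replaces $C^2_c(L;R)$ by $A$. This proves part (i).

If $L$ is saturated, the relations in part (i) span the same submodule as the elements $w(1+s)\otimes a$, for all $w\in W$, $s\in S$ and $a\in A$. The quotient of $RW$ by all $w(1+s)$ is $R_\varepsilon$, which gives the first claim in part (ii). The second follows from Lemma~\ref{LemFrob}(i), because $\varepsilon$ is trivial on $G\cap W$.
\end{proof}

This already answers Serre's question.

\begin{ex}\label{Ex61}
Let $W$ be generated by involutions $s_i$, for $i\in\mZ/61$, subject to
$$s_is_j=s_js_i\qquad\mbox{if }\;\pm(i-j)\in\{1,3,4\}\cup\{9,11,20\}.$$
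Up to order and an overall sign, the only ways in which three of these twelve differences add up to zero are $1+3-4$ and $9+11-20$. The triangles of the nerve $L$ are thus
$$\{i,i+a,i+a+b\}\quad\mbox{and}\quad\{i,i+b,i+a+b\},\qquad\mbox{for }(a,b)=(1,3)\mbox{ or }(9,11).$$
Each edge lies in two triangles. Their remaining vertices differ by $2$, $5$, $7$, $29$ or $31$, so $L$ has no $3$-simplex.

For each of the two pairs $(a,b)$ the triangles form a torus, namely the quotient of the equilaterally triangulated plane by the kernel of $\mZ^2\to\mZ/61$, $(x,y)\mapsto ax+by$. The two tori share all vertices and no edges. So $H^2(L;R)=R^2$, and $L$ is a saturated nerve for the trivial group. We find $H^3(W,RW)\cong R^2$. By extension of scalars from the prime field,
$$\dim_{\mF}H^3(W,\mF W)=2\qquad\mbox{for every field $\mF$.}$$
\end{ex}

\subsection{Hyperbolicity} For trivial $Q$, the next result is the criterion of Gromov and Moussong, see \cite[Chapter~12]{Davis2}.

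\begin{prop}\label{PropHyp}
If the $Q$-nerve $L$ is $5$-large, then $\widehat G$ and $G$ are hyperbolic.
\end{prop}
\begin{proof}
First we show that the graph $\Sigma^1$ is hyperbolic. Let $u,v$ be vertices on two geodesics from $x$ to $y$, at equal distance from $x$, and let $m$ be the median of $x,u,v$. The walls separating $m$ from $u$ separate $\{x,v\}$ from $\{u,y\}$. Those separating $m$ from $v$ separate $\{x,u\}$ from $\{v,y\}$. So each wall of the first family crosses each wall of the second.

As $L$ has no empty square, the labels of one of the two families are pairwise equal or adjacent. A reduced word in such labels has length at most three. Since $d(m,u)=d(m,v)$, we obtain $d(u,v)\le6$. Now compare each side of a geodesic triangle with a geodesic through the median of the three corners. This shows that triangles in $\Sigma^1$ are uniformly slim.

Next we show that $\Sigma^1$ is fine, meaning that each edge lies in only finitely many embedded cycles of any given length. Let $U$ be the set of labels of an embedded cycle. If $L[U]$ were disconnected, then $W_U$ would be a free product $W_{U_1}\ast W_{U_2}$, for a proper partition $U=U_1\sqcup U_2$. An embedded cycle in the Cayley graph of a free product stays in a coset of one factor, a contradiction. So $L[U]$ is connected. As $L$ is locally finite, the length of the cycle and one of its edges leave finitely many possibilities for $U$, and hence for the cycle.

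Thus $\widehat G$ acts on a fine hyperbolic graph with finite edge stabilisers and finitely many orbits of edges. By the definition in \cite{Bowditch}, it is hyperbolic relative to the vertex stabiliser $Q$. A finitely generated group which is hyperbolic relative to a hyperbolic subgroup is hyperbolic, see \cite[Corollary~2.41]{Osin}. The same then holds for the finite index subgroup $G$.
\end{proof}

\part{Applications to Serre's question}

\section{Construction of saturated nerves}\label{SecSat}

\subsection{Matchings without short cycles} The following lemma is proved by a switching argument in the style of Erd\H{o}s and Sachs \cite{ES}. Two parallel edges count as a cycle of length two.

\begin{lemma}\label{LemMatch}
For all $\Delta,g\ge1$ there exists $N_0$ with the following property. Let $V,V'$ be disjoint sets of $N\ge N_0$ vertices each, in a graph of degree at most $\Delta$. Then one can add a perfect matching between $V$ and $V'$ to the graph, such that no added edge lies on a cycle of length at most $g$.
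\end{lemma}
\begin{proof}
Let $\beta$ bound the size of a ball of radius $g$ in a graph of degree at most $\Delta+1$, and set $N_0=3\beta+1$. Add a partial matching of maximal size with the required property, and measure distances in the resulting graph. Assume that $a\in V$ and $a'\in V'$ are unmatched.

By maximality, every unmatched vertex of $V'$ is within distance $g$ of $a$. So the matching has more than $2\beta$ edges. One of them, say $bb'$ with $b\in V$, has both ends at distance more than $g$ from $a$ and from $a'$. Replace it by the two edges $ab'$ and $ba'$.

Consider a cycle of length at most $g$ through one of these two edges. If it uses only one of them, then $a$ was within distance $g$ of $b'$, or $a'$ of $b$, which is false. If it uses both, their removal leaves two paths. The path starting at $b'$ cannot end at $a'$, so it ends at $b$. Together with $bb'$ it formed a cycle of length at most $g$ before the replacement, which is also false. We have thus enlarged the matching, a contradiction.
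\end{proof}

\subsection{Realisation of modules}

\begin{prop}\label{PropSat}
Let $Q$ be a free group of finite rank and $A\neq 0$ an $RQ$-module which is finitely generated over $R$. There exists a $5$-large $Q$-nerve $L$, saturated over $R$, with $H^2_c(L;R)\cong A$ as $RQ$-modules.
\end{prop}
\begin{proof}
{\em Step 1: a complex with the correct cohomology.} Let $a_1,\dots,a_m$ span $A$ over $R$. Take finitely many defining $R$-linear relations between them, together with relations which express $q^{\pm1}a_j$ as $R$-linear combinations of $a_1,\dots,a_m$, for $q$ in a basis of $Q$. This is a finite presentation of $A$ over $RQ$. After clearing denominators or lifting coefficients, its relations take the form
$$\sum_j\rho_{ij}a_j=0\qquad\mbox{for $1\le i\le l$, with $\rho_{ij}\in\mZ Q$.}$$
We can assume $l\ge1$.

Attach $l$ loops $qc_1,\dots,qc_l$ to each vertex $q$ of the Cayley tree of $Q$. Then attach free $Q$-orbits of $2$-cells $e_1,\dots,e_m$ along non-constant edge loops, such that $\partial e_j=\sum_i\overline{\rho}_{ij}c_i$. Here the bar is the linear extension of $q\mapsto q^{-1}$. Call the resulting complex $X$. The cochains dual to edges of the tree have zero coboundary, while $\delta c_i^\ast=\sum_j\rho_{ij}e_j^\ast$. Hence $H^2_c(X;R)\cong A$, with $e_j^\ast$ representing $a_j$. In any subdivision of $X$, each triangle inside $qe_j$ has class $\pm qa_j$.

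\smallskip
{\em Step 2: subdivision.} Fix a simplicial subdivision $Y_0$ of the finite complex $Q\backslash X$. For an integer $k\ge1$, cut each edge of $Y_0$ into $k$ equal parts and each triangle into $k^2$ triangles in the standard way. Let $Y$ be the special subdivision of the result. We give $X$ the lifted triangulation.

By \ref{Dran}, $Y$ is $5$-large. Its vertex degrees are bounded independently of $k$. All open triangles of $Y_0$ contain the same number $N\ge3k^2$ of vertices of $Y$, and all other open simplices of $Y_0$ contain at most $N$.

\smallskip
{\em Step 3: grouping the vertices.} Add $N$ isolated vertices, called hubs, to the $1$-skeleton of $Y$. For each open simplex of $Y_0$ in turn, take the vertices of $Y$ inside it, complete them to a set of size $N$ with new isolated vertices, and match this set to the hubs by Lemma~\ref{LemMatch} with $g=12$. The degrees stay bounded independently of $k$, so this is possible for large $k$. Afterwards, discard the vertices which were used to complete the sets.

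We call the set of neighbours of a hub a {\em block}. The blocks partition the vertices of $Y$, and:
\begin{enumerate}[(a)]
\item each block has a vertex in every open triangle of $Y_0$;
\item every cycle through a hub has length more than $12$.
\end{enumerate}

Let $\overline L$ be the cell complex obtained from $Y$ by identifying each block to a point. It has the same edges and triangles as $Y$. Consider an embedded cycle of length at most four in $\overline L$, allowing lengths one and two. If at some vertex of the cycle the two incident edge ends are different vertices of $Y$, we join them through their hub. Doing this wherever it occurs gives a cycle of length at most $12$, so by (b) it never occurs. Every such cycle is thus the image of a cycle in $Y$.

It follows that $\overline L$ is a simplicial complex, that each $3$-cycle bounds a triangle and that each $4$-cycle has a diagonal. Applied to the four $3$-cycles of a $4$-clique, the same observation would produce a $4$-clique in $Y$, and there is none. So $\overline L$ is $5$-large of dimension two.

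\smallskip
{\em Step 4: the covering.} Choose a lift $\tilde v\in X$ of every vertex $v$ of $Y$, such that $\tilde v$ lies in $e_j$ whenever $v$ lies in the image of the open cell $e_j$. Let $L$ be obtained from $X$ by identifying $q\tilde v$ with $q\tilde v'$, for all $q\in Q$ and all $v,v'$ in a common block. Then $Q$ acts freely on $L$ with quotient $\overline L$. So $L$ is a $Q$-nerve, which is $5$-large by \ref{Covers}.

Identifying vertices does not change the coboundary from edges to triangles, so $H^2_c(L;R)\cong A$. By (a), the vertex of $L$ given by $q\in Q$ and a block lies in a triangle of class $\pm qa_j$, for each $j$. The elements $qa_1,\dots,qa_m$ span $A$ over $R$, so $L$ is saturated.
\end{proof}

\section{Cohomology in degree three}\label{Sec3}

\subsection{The realisation theorem}

\begin{thm}\label{ThmA}
Let $R$ be $\mZ$ or a prime field, $Q$ a finitely generated group and $A\ne0$ an $RQ$-module which is finitely generated over $R$. There exist a torsion-free one-ended hyperbolic group $G$ of cohomological dimension three and an epimorphism $G\to Q$, such that
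$$H^3(G,RG)\;\cong\;A\qquad\mbox{as $RG$-modules.}$$
\end{thm}
\begin{proof}
We can replace $Q$ by a free group of finite rank which surjects onto it. Take $L$ as in Proposition~\ref{PropSat} and $G$ as in \ref{DefG}. By Lemma~\ref{LemTF} and Propositions~\ref{PropH3} and~\ref{PropHyp}, it only remains to show that $G$ has one end.

Otherwise, as $G$ is torsion-free and not cyclic, Stallings's theorem gives a non-trivial decomposition $G=G_1\ast G_2$. The factors are retracts of $G$, so they are of type $FP_\infty$. The Mayer--Vietoris sequence then gives
$$H^3(G,RG)\;\cong\;\Ind_{G_1}^GH^3(G_1,RG_1)\,\oplus\,\Ind_{G_2}^GH^3(G_2,RG_2).$$
Both factors have infinite index. The right-hand side is therefore zero or not finitely generated over $R$, a contradiction.
\end{proof}

\subsection{Consequences}

\begin{cor}\label{CorSerre}
For all $n\ge3$ and $r\ge1$, there exists a group $G$ with a finite classifying space such that, for every field $\mF$:
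\begin{enumerate}[(i)]
\item $H^n(G,\mF G)$ is a simple $\mF G$-module of dimension $r$;
\item $H^i(G,\mF G)=0$ unless $i\in\{n-1,n\}$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $G_0$ be the group in Theorem~\ref{ThmA} for $R=\mZ$, $Q=\mathrm{GL}_r(\mZ)$ and $A=\mZ^r$. By \ref{UCT}, the module $H^3(G_0,\mF G_0)$ is the simple module $\mF^r$. As $G_0$ has one end, its cohomology with coefficients in $\mF G_0$ vanishes in degrees $0$ and $1$. Now apply the K\"unneth formula to $G=G_0\times\mZ^{n-3}$.
\end{proof}

\begin{rem}
Serre's question has a positive answer for $n\le2$. This is clear if $n=0$ or $G$ is finite. For $n=1$, and for $n=2$ with $G$ one-ended, it follows from \cite[Theorem~A]{Margolis}. If $G$ has more than one end, it splits over a finite subgroup, with finitely presented vertex groups of infinite index. Then $H^2(G,\mF G)$ is a direct sum of modules induced from the vertex groups, so it has no non-zero finite dimensional submodule.
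\end{rem}

\begin{rem}
For hyperbolic $G$ we have $H^3(G,R G)\cong\check H^2(\partial G;R)$ as $RG$-modules, by \cite{BM}. Hence every finitely generated subgroup of $\mathrm{GL}_r(\mZ)$ is the image of a hyperbolic group acting on the top \v{C}ech cohomology $\mZ^r$ of its own boundary.
\end{rem}

\section{Hyperbolic groups in higher degrees}\label{SecHigh}

In this section, cohomology of spaces has integral coefficients. We fix a finitely generated abelian group $A\neq0$.

\subsection{Critical complexes}

\begin{ddef}
For $n\ge3$, a finite $5$-large complex $L$ with vertex set $S$ is {\bf $n$-critical} if
\begin{enumerate}[(i)]
\item $H^{n-1}(L)\cong A$ and $H^i(L)=0$ for $i\ge n$;
\item $H^i(L[U])=0$ for all $i\ge n-1$ and all $U\subsetneq S$.
\end{enumerate}
\end{ddef}

\begin{lemma}\label{LemBase}
There exists a $3$-critical complex.
\end{lemma}
\begin{proof}
Take $L$ as in Proposition~\ref{PropSat}, with $R=\mZ$ and $Q$ trivial. As $\dim L=2$, the restriction $H^2(L)\to H^2(L[U])$ is surjective. If $s\notin U$, it annihilates the classes of the triangles containing $s$, and these span $H^2(L)$.
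\end{proof}

We identify a poset with its order complex. In particular, the poset of simplices of $L$ is the barycentric subdivision of $L$.

\begin{lemma}\label{LemUpper}
Let $L$ be $n$-critical and $B$ a proper upward closed subset of its poset of simplices. Then $H^i(B)=0$ for $i\ge n-1$.
\end{lemma}
\begin{proof}
Some vertex $s$ is not in $B$. The poset $B_0$ of all simplices other than $\{s\}$ deformation retracts onto $L[S\setminus\{s\}]$, so the claim holds for $B_0$. We pass from $B_0$ to $B$ by steps $B_j\supset B_{j+1}$, each of which deletes a minimal element $T$. The link of $T$ in $B_j$ is the barycentric subdivision of $\lk_LT$. Since $L$ is flag, $\lk_LT$ is a proper full subcomplex. Hence
$$H^{i+1}(B_j,B_{j+1})\;\cong\;\widetilde H^i(\lk_LT)\;=\;0\qquad\mbox{for $i\ge n-1$,}$$
so $H^i(B_j)\to H^i(B_{j+1})$ is surjective.
\end{proof}

\subsection{Thickening} The construction in \ref{DefPlus} and Lemma~\ref{LemLarge} are due to Osajda \cite{Osajda}. We include a proof for completeness. The effect of the construction on the vanishing range for full subcomplexes was studied in \cite{CKV}. We need to control the top non-vanishing degree as well.

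\subsubsection{}\label{DefPlus} Let $L$ be finite and $5$-large, with Coxeter group $W$ and Davis complex $\Sigma$. The simplicial complex $\Sigma^+$ has vertex set $W$, and its simplices are the sets of vertices which lie in a common cube of $\Sigma$.

Since $W$ is residually finite, it has a normal subgroup $\Gamma\subseteq\ker\varepsilon$ of finite index whose non-trivial elements move each vertex by a distance more than four in $\Sigma^+$. Then $\Gamma$ acts freely on $\Sigma$ and on $\Sigma^+$. We obtain a finite cube complex $C=\Gamma\backslash\Sigma$ and a finite simplicial complex $L^+=\Gamma\backslash\Sigma^+$, with common vertex set $V=\Gamma\backslash W$.

\begin{lemma}\label{LemLarge}
The complex $L^+$ is $5$-large.
\end{lemma}
\begin{proof}
Cycles of length at most four in $L^+$ lift to cycles, so it suffices to consider $\Sigma^+$. Note that the walls separating two adjacent vertices of $\Sigma^+$ cross pairwise.

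Take a clique in $\Sigma^+$, and two walls which both have vertices of the clique on either side. If they did not cross, they would bound disjoint half-spaces, and two vertices of the clique would be separated by both walls. So all such walls cross pairwise. Their labels thus form a simplex $T$, and by \ref{Walls} the clique lies in a coset of $W_T$. Hence $\Sigma^+$ is flag.

Assume that $u_1,u_2,u_3,u_4$ is an empty square in $\Sigma^+$. As $u_1$ and $u_3$ lie in no common cube, they are separated by two walls with distinct non-adjacent labels. These bound disjoint half-spaces $h_1\ni u_1$ and $h_3\ni u_3$. The vertices $u_2$ and $u_4$ are adjacent to both $u_1$ and $u_3$, so they lie in neither half-space. Define $h_2$ and $h_4$ in the same way. For $i\in\mZ/4$, the walls of $h_i$ and $h_{i+1}$ are distinct and separate $u_i$ from $u_{i+1}$, so they cross. The four labels form an empty square in $L$, a contradiction.
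\end{proof}

\begin{prop}\label{PropStep}
If $L$ is $n$-critical, then $L^+$ is $(n+1)$-critical.
\end{prop}
\begin{proof}
We identify $C$ with its poset of cubes. For $v\in V$, let $K_v$ be the subposet of cubes containing $v$. It is a copy of the corresponding subposet $K$ for the vertex $1$ of $\Sigma$, which is the cone on the barycentric subdivision $\partial K$ of $L$.

For $U\subseteq V$, set $C_U=\bigcup_{v\in U}K_v$. By the choice of $\Gamma$, a non-empty intersection of posets $K_v$ consists of all cubes which contain one given cube, so it is contractible. The nerve lemma shows that $L^+[U]$ is homotopy equivalent to $C_U$. It therefore suffices to compute the cohomology of the $C_U$.

For $v\notin U$, the intersection $K_v\cap C_U$ corresponds to an upward closed set $B$ of simplices of $L$. If $v$ has a neighbour in $C$ which is not in $U$, then $B$ is proper. By excision and Lemma~\ref{LemUpper},
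\begin{equation}\label{EqStep}
H^i(C_{U\cup\{v\}},C_U)\;\cong\;\widetilde H^{i-1}(B)\;=\;0
\end{equation}
whenever $i>n$, and also for $i=n$ if $v$ has a neighbour outside $U$. In particular, $H^i(C_U)=0$ for $i>n$, and $H^n(C_{U'})\to H^n(C_U)$ is surjective for all $U\subseteq U'$.

Fix $v_0\in V$. As $C$ is connected, we can enumerate $V$ as $v_0,v_1,\dots,v_r$ such that each $v_j$ with $j\ge1$ has an earlier neighbour. Adding the vertices $v_r,v_{r-1},\dots,v_1$ one at a time, we find from \eqref{EqStep} that $H^n(C_{V\setminus\{v_0\}})=0$. Since $v_0$ was arbitrary, $H^n(C_U)=0$ for all $U\subsetneq V$. It also follows that the map
\begin{equation}\label{EqOnto}
A\;\cong\;H^n(K,\partial K)\;\cong\;H^n(C,C_{V\setminus\{v_0\}})\;\to\;H^n(C)
\end{equation}
is surjective.

Finally, consider the chain map $c\mapsto\sum_{v\in V}\varepsilon(v)\,vc$ from the simplicial chains of $K$ to those of $C$. Each simplex of $\partial K$ is fixed pointwise by some $s\in S$, so for such a simplex the terms for $v$ and $vs$ cancel. We obtain a chain map $C_\bullet(K,\partial K)\to C_\bullet(C)$. Its composition with the projection onto $C_\bullet(C,C_{V\setminus\{v_0\}})\cong C_\bullet(K,\partial K)$ is $\pm\mathrm{id}$. So \eqref{EqOnto} is injective as well, and $H^n(L^+)\cong A$.
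\end{proof}

\subsection{Conclusion}

\begin{thm}\label{ThmB}
For every $n\ge3$ and every finitely generated abelian group $A$, there exists a torsion-free hyperbolic group $G$, of finite index in a right-angled Coxeter group, such that
$$H^n(G,\mZ G)\cong A\qquad\mbox{and}\qquad H^n(G,\mF G)\cong A\otimes\mF\quad\mbox{for every field $\mF$.}$$
\end{thm}
\begin{proof}
For $A=0$, take the trivial group. Otherwise, Lemma~\ref{LemBase} and Proposition~\ref{PropStep} provide an $n$-critical complex $L$. As $L$ is finite and $5$-large, $W=W_L$ is hyperbolic by the criterion of Gromov and Moussong. For $i\ge n$, only $w=1$ contributes to \eqref{EqDavis}. Hence $H^n(W,\mZ W)\cong A$ and $H^i(W,\mZ W)=0$ for $i>n$.

Let $G$ be the kernel of $W\to(\mZ/2)^S$. It has finite index and acts freely on $\Sigma$, so it is torsion-free and hyperbolic. The conclusion follows from Lemma~\ref{LemFrob}(i) and \ref{UCT}.
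\end{proof}

\end{document}
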